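\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal E}
\newcommand{\en}{\mathsf e}
\newcommand{\Tloc}{\mathbf T_{\textup{loc}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\title[Local $Tb$ Theorem for Riesz Transforms]{On the Local $Tb$ Theorem for Riesz Transforms: All Exponents without a Buffer}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 42B20 Secondary: 28A75, 31B15}
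\keywords{Local $Tb$ theorem, Hofmann's problem, Riesz transform, Cotlar inequality, monotonicity formula}

\begin{document}

\begin{abstract}
We prove a local $Tb$ theorem for the $s$-dimensional Riesz transform in $\RR^d$, $1<s<d$, with respect to an arbitrary non-atomic measure. The test functions are complex valued and lie in $L^p$, for any $p>1$. Their truncated transforms need only be integrable against the test functions themselves. For Riesz transforms this solves Hofmann's problem, for all exponents, with neither a buffer nor maximal truncations in the hypotheses. The main point is a Cotlar inequality for a single test function, which we derive from a monotonicity inequality for its Riesz energy.
\end{abstract}

\maketitle

\section{Introduction}

A local $Tb$ theorem deduces the $L^2$ boundedness of a singular integral $T$ from its action on one non-degenerate function $b_Q$ for each cube $Q$. In the first such theorem, due to Christ \cite{Christ}, the functions $b_Q$ and $Tb_Q$ are bounded. With layer potentials and free boundary problems in view, Hofmann \cite[\S3.3.1]{Hofmann} asked whether it is enough to have normalized bounds for
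\begin{equation}\label{e.hofmann}
b^1_Q\in L^{p_1},\qquad b^2_Q\in L^{p_2},\qquad
\mathbf 1_QTb^1_Q\in L^{p_2'},\qquad \mathbf 1_QT^*b^2_Q\in L^{p_1'},
\end{equation}
where $1<p_1,p_2<\infty$ are arbitrary and $p'$ is the exponent conjugate to $p$.

We answer this question affirmatively for the Riesz transforms, in every codimension and for general measures. In codimension one the operator is the gradient of the harmonic single layer potential.

Fix a real number $1<s<d$, and let $K(x)=x/|x|^{s+1}$ on $\RR^d$. For a finite measure $\nu$, set
\[
R_\eps\nu(x):=\int_{|x-y|>\eps}K(x-y)\,d\nu(y),\qquad R_*\nu:=\sup_{\eps>0}|R_\eps\nu|.
\]
Given a Radon measure $\mu\ge0$, let $\mathbf T$ be the supremum over $\eps>0$ of the norms of the operators $u\mapsto R_\eps(u\mu)$ on $L^2(\mu)$. We say that $R$ is bounded on $L^2(\mu)$ if $\mathbf T<\infty$. This is not assumed in advance.

\begin{definition}
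Let $1<p<\infty$ and $\mathbf A\ge1$. A complex valued function $b$ is \emph{$p$-accretive on a cube $Q$ with constant $\mathbf A$} if it vanishes outside $Q$, and
\[
\int b\,d\mu=\mu(Q),\qquad \int|b|^p\,d\mu\le\mathbf A^p\mu(Q).
\]
\end{definition}

\begin{theorem}\label{t.main}
Let $1<s<d$ and $1<p<\infty$, and let $\mu$ be a non-atomic Radon measure on $\RR^d$. Suppose that on every cube $Q$ there is a $p$-accretive function $b_Q$, with constant $\mathbf A$, such that
\begin{equation}\label{e.test}
\sup_{\eps>0}\int_Q|R_\eps(b_Q\mu)|\,|b_Q|\,d\mu\le\Tloc\,\mu(Q).
\end{equation}
Then $\mathbf T\lesssim_{d,s,p,\mathbf A}\Tloc$.
\end{theorem}

The hypothesis is necessary, as $b_Q=\mathbf 1_Q$ shows. It also follows from \eqref{e.hofmann}, understood as in \cite{MMT,MMP} to hold uniformly over the truncations. Indeed, the kernel is odd, so we may assume $p_1\ge p_2$. Then H\"older's inequality gives \eqref{e.test} for $b^1_Q$.

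For perfect dyadic operators the conditions \eqref{e.hofmann} suffice for all exponents \cite{AHMTT}. For Calder\'on--Zygmund operators and Lebesgue measure they suffice when $1/p_1+1/p_2\le1$. This is due to Auscher--Yang \cite{AY}, with direct proofs by Auscher--Routin \cite{AR} and Lacey--V\"ah\"akangas \cite{LV}. Lacey--Martikainen \cite{LM} treated non-doubling measures for $p_1=p_2=2$. Hyt\"onen--Nazarov \cite{HN} reached all exponents by assuming more: either a `buffer', that is, $\mathbf 1_{2Q}$ in place of $\mathbf 1_Q$, or bounds on maximal truncations.

The closest earlier result is that of Martikainen--Mourgoglou--Tolsa \cite{MMT}. For antisymmetric $s$-dimensional kernels and $p_1,p_2\le2$, they removed the buffer when
\[
\frac1{p_1}+\frac1{p_2}<1+\frac1{s\max\{p_1,p_2\}}.
\]
This is no restriction if $s\le1$. For $p_1=p_2=p$ it reads $p>2-1/s$. Merlo--Mourgoglou--Puliatti \cite{MMP} have recently removed the antisymmetry, in the same range, and they leave the other exponents open. We know of no earlier result beyond this range, even for the Riesz transform on an Ahlfors regular set of codimension one. Our proof depends on the form of $K$, and we make no claim about general kernels.

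The proof works with one test function at a time, and it has the following further consequence. Say that $\mu$ has \emph{$s$-growth} if $\mu(B(x,r))\le r^s$ for all balls.

\begin{theorem}\label{t.one}
Let $1<s<d$ and $1<p<\infty$, and let $\mu$ have $s$-growth. Suppose that $b\in L^p(\mu)$ is real and compactly supported, and that
$\sup_{\eps>0}\int|R_\eps(b\mu)|\,|b|\,d\mu<\infty$.
Then $R_*(b\mu)<\infty$ at $\mu$-almost every point of $\{b\ne0\}$. Moreover, every subset of $\{b\ne0\}$ of positive measure contains a set $G$ of positive measure such that $R$ is bounded on $L^2(\mu|_G)$.
\end{theorem}

Both theorems have a geometric meaning when $s$ is an integer. An Ahlfors $s$-regular measure that satisfies the hypothesis of Theorem~\ref{t.main} is uniformly rectifiable, by \cite{NToV1} if $s=d-1$ and by the recent preprint \cite{OAI} otherwise. If $s=d-1$, then Theorem~\ref{t.one} and \cite{NToV2} show that $b$ vanishes $\mu$-almost everywhere on each purely unrectifiable set of finite $\mathcal H^{s}$ measure.

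\subsection*{Outline of the proof}
By known results, the task is to control the maximal truncations of $\nu=b_Q\mu$. To bound $R_r\nu(x)$, one integrates $R\nu$ against $\phi\nu$, where $\phi$ is a bump function at scale $r$. The part of $\nu$ near $x$ then contributes
\begin{equation}\label{e.obstacle}
\frac12\iint\{\phi(y)-\phi(z)\}K(y-z)\,d\nu(y)\,d\nu(z).
\end{equation}
When $s$ is large and $p$ is near $1$, this integral need not converge absolutely. We bound it by a local version of the Riesz energy $\iint|y-z|^{1-s}d\nu\,d\nu$. The energy is positive even when $\nu$ changes sign, and it is controlled in three steps.

First, pairing $R\nu$ with the vector field $x$ shows that the total energy is finite. This is the classical virial, or Pohozaev, identity.

Second, a truncated radial field shows that the energy in a ball of radius $\rho$ decays like $\rho^{s-1}$, up to terms of lower order. The model is the monotonicity formula for stationary varifolds and harmonic maps \cite{Allard,Price}; see \cite{Rodiac} for stationary potentials of measures in the plane. Our energy is non-local, so we use the classical computation only for the principal symbol, and then apply G\aa rding's inequality.

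Third, a function in $L^p(\mu)$ with $p>1$ cannot concentrate on sets of dimension $s-1$. A stopping time argument plays this against the second step. It shows that if the truncations at $x$ are at most $N$, and the normalized local energies are at most $N^2$, then these energies are in fact at most a multiple of $N^{2-p}$. Through \eqref{e.obstacle}, the truncations obey the same bound. Since $2-p<1$, the number $N$ is bounded.

The reduction to a Cotlar inequality and the first step are in \S\ref{s.reduction}. The second step is in \S\ref{s.inequalities}, and the third in \S\ref{s.energy}. The Cotlar inequality is proved in \S\ref{s.cotlar}.

\subsection*{Notation}
Balls are closed and Euclidean, and $cB$ is the concentric dilate of $B$. The total variation of a measure $\sigma$ is $\|\sigma\|$. We write $\widehat\sigma(\xi)=\int e^{-ix\cdot\xi}d\sigma(x)$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, and $H^a$ is the $L^2$ Sobolev space of order $a$. Implied constants may always depend on $d$, $s$ and $p$. Throughout,
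\[
g(x):=|x|^{1-s},\qquad 2\alpha:=d-s+1\in(1,d).
\]
Thus $\nabla g=(1-s)K$, and $\widehat g(\xi)=c|\xi|^{-2\alpha}$ with $c>0$.

\section{The Reduction to a Cotlar Inequality}\label{s.reduction}

\subsection{Big Pieces}
We take two results from non-homogeneous Calder\'on--Zygmund theory. Part (1) below is a case of \cite[Proposition 4.2]{MMT}, which rests on the $Tb$ theorem of Nazarov--Treil--Volberg \cite{NTV}. Part (2) is Tolsa's good lambda method \cite[Theorem 2.22]{Tolsa}, in the form used in \cite[\S4]{MMT}. The idea of combining them is from \cite{MMV}.

\begin{theorem}\label{t.known}
Let $\mu$ have $s$-growth, and let $T$ be one of the $d$ coordinates of $R$.
\begin{enumerate}
\item There is $c_1=c_1(p,\mathbf A)\in(0,1)$ with this property. Suppose that $b$ is $p$-accretive on $Q$ with constant $\mathbf A$, and that for some set $E$,
\[
\int_E|b|\,d\mu\le c_1\mu(Q),\qquad \int_{Q\setminus E}R_*(b\mu)\,d\mu\le C_1\mu(Q).
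\]
Then there is $G\subset Q\setminus E$ with $\mu(G)\ge c_2\mu(Q)$, such that $T$ has norm at most $C_2$ on $L^2(\mu|_G)$. The constants $c_2,C_2>0$ depend only on $d,s,p,\mathbf A,C_1$.
\item Suppose that every cube $Q$ contains a set $G$ with $\mu(G)\ge c_2\mu(Q)$, such that $T$ has norm at most $C_2$ on $L^2(\mu|_G)$. Then $T$ is bounded on $L^2(\mu)$, with a bound that depends only on $d,s,c_2,C_2$.
\end{enumerate}
\end{theorem}

\subsection{The Energy and the Force}
For a finite real measure $\sigma$ of compact support, define
\[
\En(\sigma):=(2\pi)^{-d}\int\widehat g\,|\widehat\sigma|^2\,d\xi,\qquad
\mathbf B(\sigma):=\sup_{\eps>0}\int|R_\eps\sigma|\,d|\sigma|.
\]
Either may be infinite. We use the smooth kernels
\[
g_\eps(x):=(\eps^2+|x|^2)^{(1-s)/2},\qquad K_\eps(x):=x\,(\eps^2+|x|^2)^{-(s+1)/2}.
\]
Writing $g_\eps$ as a superposition of Gaussians, one finds that $\widehat{g_\eps}(\xi)$ is a fixed positive multiple of $\int_0^\infty e^{-a\eps^2-|\xi|^2/4a}a^{-\alpha-1}\,da$. Hence, for $\xi\neq0$,
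\begin{equation}\label{e.ghat}
0\le\widehat{g_\eps}\uparrow\widehat g\quad\text{as }\eps\downarrow0,\qquad|\nabla\widehat{g_\eps}|\le|\nabla\widehat g|.
\end{equation}
Also $K_\eps(x)=K(x)m(|x|/\eps)$, where $m(t)=(1+t^{-2})^{-(s+1)/2}$ increases from $0$ to $1$. So $K_\eps*\sigma=\int_0^\infty R_{\eps t}\sigma\,m'(t)\,dt$, and
\begin{equation}\label{e.smooth}
\int|K_\eps*\sigma|\,d|\sigma|\le\mathbf B(\sigma).
\end{equation}

\begin{lemma}\label{l.virial}
Let $\nu$ be a finite real measure without atoms, supported in a set of diameter $D<\infty$. Then
\[
D^{1-s}\nu(\RR^d)^2\lesssim\En(\nu)\le2D\,\mathbf B(\nu).
\]
\end{lemma}

\begin{proof}
Let $I(\eps)=\iint g_\eps(x-y)\,d\nu(x)\,d\nu(y)$, and fix $x_0\in\supp\nu$. Differentiation gives
$\partial_\eps(\eps^{s-1}g_\eps(x))=(s-1)\eps^{s-2}\,x\cdot K_\eps(x)$. Since $K_\eps$ is odd, \eqref{e.smooth} yields
\[
\bigl(\eps^{s-1}I(\eps)\bigr)'=2(s-1)\eps^{s-2}\int(x-x_0)\cdot(K_\eps*\nu)(x)\,d\nu(x)
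\le2(s-1)\eps^{s-2}D\,\mathbf B(\nu).
\]
The functions $\eps^{s-1}g_\eps$ are bounded by $1$ and tend to zero away from the origin. As $\nu$ has no atoms, $\eps^{s-1}I(\eps)\to0$ when $\eps\to0$. Integrating, we get $I(\eps)\le2D\,\mathbf B(\nu)$. By \eqref{e.ghat}, $I(\eps)\to\En(\nu)$, and the upper bound follows.

For the lower bound, take a smooth bump $u$ at scale $D$ that equals $1$ on $\supp\nu$. By the Cauchy--Schwarz inequality,
\[
\nu(\RR^d)^2=\Bigl(\int u\,d\nu\Bigr)^2\lesssim\En(\nu)\int|\xi|^{2\alpha}|\widehat u|^2\,d\xi\lesssim D^{s-1}\En(\nu).\qedhere
\]
\end{proof}

Suppose that $\mathbf B(\nu)<\infty$. By \eqref{e.smooth}, the vector measures $(K_\eps*\nu)\nu$ converge weakly along some sequence $\eps_k\to0$. We fix one such limit $f$ and call it the \emph{force} on $\nu$. It satisfies $\|f\|\le\mathbf B(\nu)$.

\subsection{The Cotlar Inequality}\label{ss.setup}
The following assumptions hold in this subsection and in \S\S\ref{s.inequalities}--\ref{s.cotlar}. The measure $\mu$ has $s$-growth and compact support, and $1<p\le2$. The function $b\in L^p(\mu)$ is real, and $\nu:=b\mu$ satisfies $\mathbf B(\nu)<\infty$. In particular $\En(\nu)<\infty$. With $f$ the force on $\nu$, we set
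\[
\lambda:=|f|+|b|^p\mu.
\]
By H\"older's inequality, every ball $B$ satisfies
\begin{equation}\label{e.holder}
|\nu|(B)^p\le\mu(B)^{p-1}\lambda(B).
\end{equation}

\begin{definition}
Let $\eta>0$, and let $B$ be a ball of radius $r$ centered on $\supp\mu$. It is \emph{doubling} if $\mu(50B)\le50^{s+1}\mu(B)$. It is \emph{$\eta$-bad} if it is doubling and
\[
\Bigl|\int\phi\,d\nu\Bigr|\le\eta\,\mu(B)
\]
for every real $\phi$ supported in $5B$ with $|\phi|\le1$ and Lipschitz constant at most $2/r$.
\end{definition}

Here is our main lemma. No bound on the operator appears in it, and no second test function.

\begin{lemma}\label{l.cotlar}
Let $x\in\supp\mu$, $L\ge1$, $\eta>0$ and $0<r_1\le\infty$. Suppose that
\begin{equation}\label{e.maximal}
\lambda(B(x,r))\le L\,\mu(B(x,r)),\qquad r>0,
\end{equation}
and that no ball $B(x,r)$ with $r<r_1$ is $\eta$-bad. Then
\[
R_*\nu(x)\lesssim_{L,\eta}1+r_1^{-s}\|\nu\|.
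\]
\end{lemma}

Note that \eqref{e.maximal} and \eqref{e.holder} imply
\begin{equation}\label{e.maximal2}
|\nu|(B(x,r))\le L\,\mu(B(x,r))\le Lr^s,\qquad r>0.
\end{equation}
We first deduce the two theorems from the lemma.

\subsection*{A conditional proof of Theorem~\ref{t.main}}
Lowering $p$, we may assume $p\le2$. Since $K$ is real, we may replace each $b_Q$ by its real part. Lemma~\ref{l.virial}, applied to $b_Q\mu$, gives $\mu(Q)\lesssim\Tloc(\diam Q)^s$ for all cubes. Both $\mathbf T$ and $\Tloc$ scale linearly when $\mu$ is multiplied by a constant. So we may assume that $\mu$ has $s$-growth and $\Tloc\le1$, and we must show $\mathbf T\lesssim1$. In this proof the implied constants may also depend on $\mathbf A$.

Fix a cube $Q$ with $\mu(Q)>0$. By Theorem~\ref{t.known}, it suffices to find a function $\widetilde b$, $p$-accretive on $Q$ with constant $\mathbf A+1$, and a set $E$, such that
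\begin{equation}\label{e.goal}
\int_E|\widetilde b|\,d\mu\le c_1\mu(Q),\qquad\int_{Q\setminus E}R_*(\widetilde b\mu)\,d\mu\lesssim\mu(Q).
\end{equation}
Here $c_1=c_1(p,\mathbf A+1)$. Replace $\mu$ by $\mu|_Q$, and take $b=b_Q$ and $\eta=c_1/2$. We are then in the setting of \S\ref{ss.setup}, with $\|\lambda\|\lesssim\mu(Q)$.

\smallskip\noindent\emph{Perturbation of $b$.}
The bad balls may carry much of the mass of $|b|$, so we modify $b$ on them. A ball centered on $\supp\mu$ with radius at least $\diam Q$ is not bad, since we can take $\phi=1$ on $Q$. By the Vitali covering lemma, there are disjoint bad balls $B_j=B(x_j,\rho_j)$ such that $Z:=\bigcup_j4B_j$ contains every bad ball. They lie in a bounded set, so we can order them so that $\rho_1\ge\rho_2\ge\cdots$.

Choose $\phi_j$ with $\mathbf 1_{4B_j}\le\phi_j\le\mathbf 1_{5B_j}$ and Lipschitz constant $1/\rho_j$. Put $\phi_0=0$, and
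\[
\chi_j:=\max_{i\le j}\phi_i-\max_{i<j}\phi_i,\qquad\chi:=\sum_{j\ge1}\chi_j.
\]
Then $\chi_j\ge0$ is supported in $5B_j$. Because the radii decrease, its Lipschitz constant is at most $2/\rho_j$. Also $\chi\le1$, with equality on $Z$. Since $B_j$ is bad, the number $a_j:=\mu(B_j)^{-1}\int\chi_j\,d\nu$ satisfies $|a_j|\le\eta$. Define
\[
\widetilde b:=(1-\chi)b+\sum_ja_j\mathbf 1_{B_j\cap Q}.
\]
We have $\int\widetilde b\,d\mu=\mu(Q)$ and $|\widetilde b|\le|b|+\eta$. Thus $\widetilde b$ is $p$-accretive with constant $\mathbf A+1$. On $Z$ we have $|\widetilde b|\le\eta$.

Let $H$ be the set of points that lie outside $\supp\mu$ or fail \eqref{e.maximal}. By the Besicovitch covering theorem, $\mu(H)\lesssim\mu(Q)/L$. With $E:=Z\cup H$, it follows that
\[
\int_E|\widetilde b|\,d\mu\le\bigl\{\eta+CL^{-1/p'}\bigr\}\mu(Q).
\]
A choice of $L=L(d,s,p,\mathbf A)$ gives the first half of \eqref{e.goal}.

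\smallskip\noindent\emph{The maximal truncations.}
Fix $x\notin E$ and $\eps>0$. Lemma~\ref{l.cotlar}, with $r_1=\infty$, gives $R_*\nu(x)\lesssim1$. We have $\nu-\widetilde b\mu=\sum_j\beta_j$, where
$\beta_j:=\chi_j\nu-a_j\mu|_{B_j}$.
Each $\beta_j$ has total mass zero and is supported in $5B_j$. Moreover $\sum_j|\beta_j|\le|\nu|+\mu$.

Suppose first that $x\in10B_j$. As $x\notin4B_j$, we have $|R_\eps(\mu|_{B_j})(x)|\le1$. The quantity $R_\eps(\chi_j\nu)(x)$ vanishes if $\eps\ge15\rho_j$. Otherwise it equals
\[
\chi_j(x)\{R_\eps\nu(x)-R_{15\rho_j}\nu(x)\}+\int_{\eps<|x-y|\le15\rho_j}K(x-y)\{\chi_j(y)-\chi_j(x)\}\,d\nu(y).
\]
The integral is bounded, by \eqref{e.maximal2} and the Lipschitz bound on $\chi_j$. So $|R_\eps\beta_j(x)|\lesssim1$.

Suppose next that $\delta:=|x-x_j|>10\rho_j$. If $\eps<\delta/2$, the cancellation of $\beta_j$ gives $|R_\eps\beta_j(x)|\lesssim\rho_j\delta^{-s-1}\|\beta_j\|$. If $\eps\ge\delta/2$, then $5B_j\subset B(x,3\eps)$ and $|R_\eps\beta_j(x)|\le\eps^{-s}\|\beta_j\|$. The terms of this last kind add up to at most $\eps^{-s}(|\nu|+\mu)(B(x,3\eps))\lesssim1$. Altogether,
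\[
R_*(\widetilde b\mu)(x)\lesssim1+\sum_j\mathbf 1_{10B_j}(x)+\sum_{j\,:\,x\notin10B_j}\frac{\rho_j\|\beta_j\|}{|x-x_j|^{s+1}}.
\]
The balls $B_j$ are doubling and disjoint, so the first sum has integral $\lesssim\mu(Q)$. By $s$-growth, the second has integral $\lesssim\sum_j\|\beta_j\|\lesssim\mu(Q)$. This proves \eqref{e.goal}. \qed

\subsection*{A conditional proof of Theorem~\ref{t.one}}
We may assume that $p\le2$ and that $\mu$ has compact support. Almost every $x$ is a Lebesgue point of $b$ and satisfies \eqref{e.maximal} for some $L$. Suppose also that $b(x)\ne0$. For $B=B(x,r)$, take $\mathbf 1_B\le\phi\le\mathbf 1_{2B}$ with Lipschitz constant $1/r$. If $B$ is doubling and $r$ is small, then
\[
\Bigl|\int\phi\,d\nu\Bigr|\ge|b(x)|\mu(B)-\int_{2B}|b-b(x)|\,d\mu>\tfrac12|b(x)|\mu(B).
\]
Lemma~\ref{l.cotlar}, with $\eta=|b(x)|/2$, gives $R_*\nu(x)<\infty$.

Now let $F\subset\{b\ne0\}$ have positive measure. Take a small cube $Q$, with $\mu(\partial Q)=0$, centered at a point of $F$ that is a density point of $F$ and an $L^p$ Lebesgue point of $b$. A multiple $b_Q$ of $b\mathbf 1_Q$ is then $p$-accretive with constant $2$, and $\int_{Q\setminus F}|b_Q|\,d\mu\le\frac12c_1(p,2)\mu(Q)$. At interior points of $Q$, finiteness of $R_*\nu$ implies that of $R_*(b_Q\mu)$. So Theorem~\ref{t.known}(1) applies with $E=(Q\setminus F)\cup\{R_*(b_Q\mu)>C_1\}$, if $C_1$ is large. We obtain a subset of $F$ of positive measure on which the first coordinate of $R$ is bounded. Repeat the argument inside this subset for the second coordinate, and so on. \qed

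\begin{remark}
Theorem~\ref{t.main} is false for $p=1$. Let $\mu=\sigma+e^{-|x|^2}dx$, where $\sigma$ is the natural measure on the corner Cantor set of dimension $s$. Then $R$ is unbounded on $L^2(\sigma)$, see \cite{MT}, and hence on $L^2(\mu)$. Define $b_Q\ge0$ by $b_Q\mu=\mu(Q)|Q|^{-1}\mathbf 1_Q\,dx$. Its $L^1(\mu)$ norm is $\mu(Q)$, and $|R_\eps(b_Q\mu)|\lesssim\mu(Q)(\diam Q)^{-s}\lesssim1$.
\end{remark}

It remains to prove Lemma~\ref{l.cotlar}.

\section{Inequalities for the Energy}\label{s.inequalities}

We will often normalize a ball $B(y,\rho)$ to be the unit ball. To do so, push $\mu$, $\nu$, $f$ and $\lambda$ forward by $z\mapsto(z-y)/\rho$, and multiply them by $\rho^{-s}$. This preserves the assumptions of \S\ref{ss.setup} and the size of the truncated transforms. It divides energies by $\rho^{s+1}$.

\subsection{Two Local Energies}
Fix a real radial $\varphi\in C_c^\infty(B(0,1))$ with $\widehat\varphi(\xi)=1+O(|\xi|^d)$ at the origin, and let $\varphi_t=t^{-d}\varphi(\cdot/t)$. Define
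\[
\en(y,\rho):=\int_0^\rho\int_{B(y,\rho)}t^{2\alpha}|\varphi_t*\nu(z)|^2\,dz\,\frac{dt}t.
\]
Fix also a smooth $\psi$ with $\mathbf 1_{B(0,2)}\le\psi\le\mathbf 1_{B(0,3)}$, and set
\[
\psi_{y,\rho}:=\psi\Bigl(\frac{\cdot-y}\rho\Bigr),\qquad\nu_{y,\rho}:=\psi_{y,\rho}\,\nu.
\]
The quantity $\en(y,\rho)$ is suited to covering arguments, and $\En(\nu_{y,\rho})$ to Fourier analysis. The next lemma lets us pass between them.

\begin{lemma}\label{l.local}
We have $\en(y,\rho)\lesssim\En(\nu)<\infty$, and
\[
\en(y,\rho)\lesssim\En(\nu_{y,\rho})\lesssim\en(y,4\rho)+\rho^{1-s}|\nu|(B(y,5\rho))^2.
\]
\end{lemma}

\begin{proof}
By Plancherel's theorem, $\int_0^\infty t^{2\alpha}\|\varphi_t*\sigma\|_2^2\,dt/t$ is a constant multiple of $\En(\sigma)$. For $t\le\rho$ we have $\varphi_t*\nu=\varphi_t*\nu_{y,\rho}$ on $B(y,\rho)$. This gives the two upper bounds for $\en(y,\rho)$.

For the last inequality let $y=0$ and $\rho=1$. The function $\widetilde\varphi=\dv(x\varphi)$ satisfies $\widetilde\varphi_t=-t\,\partial_t\varphi_t$. So for a Schwartz function $u$,
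\[
\int\psi u\,d\nu=\int\varphi*\varphi*(\psi u)\,d\nu+2\int_0^1\int_{B(0,4)}(\varphi_t*\nu)\bigl(\widetilde\varphi_t*(\psi u)\bigr)\,dz\,\frac{dt}t.
\]
The first term is $O(\|u\|_2\,|\nu|(B(0,5)))$. The Fourier transform of $\widetilde\varphi$ vanishes to order $d>\alpha$ at the origin, and therefore
\[
\int_0^\infty t^{-2\alpha}\|\widetilde\varphi_t*(\psi u)\|_2^2\,\frac{dt}t\lesssim\|\psi u\|_{H^\alpha}^2\lesssim\|u\|_{H^\alpha}^2.
\]
By the Cauchy--Schwarz inequality and duality, $\|\psi\nu\|_{H^{-\alpha}}^2\lesssim\en(0,4)+|\nu|(B(0,5))^2$. Finally $\En(\sigma)\lesssim\|\sigma\|_{H^{-\alpha}}^2+\|\sigma\|^2$ for any $\sigma$, since $\widehat g$ is locally integrable.
\end{proof}

\subsection{The Commutator}
Let $v\in C_c^\infty(\RR^d;\RR^d)$, and let $\sigma$ be a finite real measure with compact support and finite energy. We give a meaning to \eqref{e.obstacle} by setting
\[
\mathcal Q_v(\sigma):=\lim_{\eps\to0}\iint\{v(x)-v(y)\}\cdot K_\eps(x-y)\,d\sigma(x)\,d\sigma(y).
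\]
Bounds for this form by the energy are well known in the study of mean field limits, see \cite{NRS}. We need only a crude one, but we also need the principal symbol. Fix a smooth radial $\theta$, with $0\le\theta\le1$, that vanishes near the origin and equals $1$ for $|\xi|\ge1$.

\begin{lemma}\label{l.commutator}
The limit exists, and
\begin{equation}\label{e.commutator}
|\mathcal Q_v(\sigma)|\lesssim\bigl\|\langle\xi\rangle^{1+2\alpha}\,\widehat v\bigr\|_1\bigl\{\En(\sigma)+\|\sigma\|^2\bigr\}.
\end{equation}
Moreover $\mathcal Q_v(\sigma)=\langle A_v\sigma,\sigma\rangle+O(\|v\|_\infty\|\sigma\|^2)$. Here $A_v$ is a pseudodifferential operator with symbol in $S^{-2\alpha}_{1,0}$, whose principal symbol is $a_v(x,\xi)\,\widehat g(\xi)$, where
\begin{equation}\label{e.symbol}
(s-1)\,a_v(x,\xi)=\dv v(x)-2\alpha\sum_{i,j}\frac{\xi_i\xi_j}{|\xi|^2}\,\partial_jv_i(x).
\end{equation}
\end{lemma}

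\begin{proof}
We have $\widehat{K_\eps}(\xi)=-i\xi\,\widehat{g_\eps}(\xi)/(s-1)$. By \eqref{e.ghat}, the functions $(1-\theta)\widehat{K_\eps}$ converge in $L^1$. The corresponding part of the double integral thus converges, and its limit is $O(\|v\|_\infty\|\sigma\|^2)$.

With $k^\eps:=\theta\widehat{K_\eps}$, the remaining part is
\[
(2\pi)^{-2d}\iint\widehat v(\xi-\zeta)\cdot\{k^\eps(\zeta)-k^\eps(\xi)\}\,\widehat\sigma(\zeta)\overline{\widehat\sigma(\xi)}\,d\zeta\,d\xi.
\]
By \eqref{e.ghat}, $|\nabla k^\eps(\xi)|\lesssim\langle\xi\rangle^{-2\alpha}$ uniformly in $\eps$. Peetre's inequality then gives
\[
|k^\eps(\zeta)-k^\eps(\xi)|\lesssim\langle\xi-\zeta\rangle^{1+2\alpha}\langle\xi\rangle^{-\alpha}\langle\zeta\rangle^{-\alpha}.
\]
Young's inequality and dominated convergence now give the existence of the limit, and \eqref{e.commutator}. The limit of this part is $\langle A_v\sigma,\sigma\rangle$, where
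\[
A_v=\sum_l\,[v_l,k_l(D)],\qquad k(\xi)=-i\,\theta(\xi)\,\xi\,\widehat g(\xi)/(s-1).
\]
The principal symbol of $A_v$ is $i\sum_{l,j}\partial_{\xi_j}k_l\,\partial_jv_l$. Since $\nabla\widehat g=-2\alpha\,\xi|\xi|^{-2}\,\widehat g$, this is $a_v\widehat g$ for $|\xi|>1$.
\end{proof}

The testing condition enters through the next lemma. Define the Poisson average
\[
P(y,\rho):=\int\frac{\rho}{(\rho+|z-y|)^{s+1}}\,d|\nu|(z)=(s+1)\rho\int_0^\infty\frac{|\nu|(B(y,t))}{(\rho+t)^{s+2}}\,dt.
\]

\begin{lemma}\label{l.balance}
If $v$ is a smooth vector field supported in $B(y,\rho)$, with $|v|\le1$, then
\[
\Bigl|\tfrac12\mathcal Q_v(\nu_{y,\rho})+R_\rho\nu(y)\cdot\int v\,d\nu\Bigr|\lesssim|f|(B(y,\rho))+P(y,\rho)\,|\nu|(B(y,\rho)).
\]
\end{lemma}

\begin{proof}
The measure $\sigma=\nu_{y,\rho}$ has finite energy by Lemma~\ref{l.local}. Since $v\nu=v\sigma$ and $K_\eps$ is odd,
\[
\int v\cdot(K_\eps*\nu)\,d\nu=\frac12\iint\{v(x)-v(z)\}\cdot K_\eps(x-z)\,d\sigma(x)\,d\sigma(z)+\int v\cdot K_\eps*(\nu-\sigma)\,d\nu.
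\]
The measure $\nu-\sigma$ vanishes on $B(y,2\rho)$. Letting $\eps=\eps_k\to0$, we get
\[
\int v\cdot df=\tfrac12\mathcal Q_v(\sigma)+\int v\cdot K*(\nu-\sigma)\,d\nu.
\]
On $B(y,\rho)$, the size and smoothness of $K$ give $|K*(\nu-\sigma)-R_\rho\nu(y)|\lesssim P(y,\rho)$.
\end{proof}

\subsection{The Monotonicity Inequality}
In the following lemma it is essential that $C_0$ does not depend on $\tau$.

\begin{lemma}\label{l.monotone}
There is $C_0=C_0(d,s)$ such that for every $0<\tau<1/6$, and some $C_\tau=C_\tau(d,s)$,
\[
\en(y,\tau\rho)\le C_0\tau^{s-1}\en(y,4\rho)+C_\tau\,\rho^{s+1}\Bigl\{\frac{|f|(B(y,\rho))}{\rho^s}+P(y,\rho)^2+|R_\rho\nu(y)|^2\Bigr\}
\]
for all $y\in\RR^d$ and $\rho>0$.
\end{lemma}

\begin{proof}
Let $y=0$ and $\rho=1$, and write $\sigma=\nu_{0,1}$. Implied constants are independent of $\tau$. Take
\[
v(x):=x\,w(|x|)\,\psi(4x),\qquad w(r):=(1+r^2/\tau^2)^{(1-s)/2}.
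\]
Then $|v|\le1$, and $v$ is supported in $B(0,3/4)$.

For $r=|x|<1/2$ we have $\partial_jv_i=w\,\delta_{ij}+w'x_ix_j/r$. We insert this in \eqref{e.symbol}, and use that $d-2\alpha=s-1$ and $w'\le0$:
\begin{align*}
(s-1)\,a_v(x,\xi)&=(s-1)w+rw'-2\alpha\,rw'\,\frac{(x\cdot\xi)^2}{r^2|\xi|^2}\\
&\ge(s-1)w+rw'=(s-1)(1+r^2/\tau^2)^{-(s+1)/2}.
\end{align*}
In this region, therefore, $a_v\ge c\,\psi_{0,\tau}^2$ with $c=10^{-(s+1)/2}$. For $|x|\ge1/2$ we have $\psi_{0,\tau}=0$ and $|\nabla v|\lesssim\tau^{s-1}$. Hence there is $C=C(d,s)$ such that
\[
a_v(x,\xi)-c\,\psi_{0,\tau}(x)^2+C\tau^{s-1}\ge\tau^{s-1},\qquad x\in\RR^d,\ \xi\ne0.
\]

Let $J$ be the Fourier multiplier with symbol $\theta\widehat g$. We have shown that
\[
A:=A_v-c\,\psi_{0,\tau}J\psi_{0,\tau}+C\tau^{s-1}J
\]
is an operator of order $-2\alpha$ whose principal symbol is at least $\tau^{s-1}\widehat g$. G\aa rding's inequality \cite[Chapter 7, \S6]{Taylor} says that for such an operator, $\operatorname{Re}\langle Au,u\rangle\ge-C_\tau\|u\|_{H^{-d}}^2$ for all $u\in H^{-\alpha}$. We apply it to $\sigma$, noting that $\|\sigma\|_{H^{-d}}\lesssim\|\sigma\|$.

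We have $\En(\sigma)=\langle J\sigma,\sigma\rangle+O(\|\sigma\|^2)$, and likewise for $\psi_{0,\tau}\sigma=\nu_{0,\tau}$. By Lemma~\ref{l.commutator}, and after enlarging $C_\tau$,
\[
c\,\En(\nu_{0,\tau})\le C\tau^{s-1}\En(\sigma)+\mathcal Q_v(\sigma)+C_\tau\|\sigma\|^2.
\]
Since $\|\sigma\|\le|\nu|(B(0,5))\lesssim P(0,1)$, Lemma~\ref{l.balance} gives
\[
|\mathcal Q_v(\sigma)|\lesssim|f|(B(0,1))+P(0,1)^2+|R_1\nu(0)|^2.
\]
By Lemma~\ref{l.local}, $\en(0,\tau)\lesssim\En(\nu_{0,\tau})$ and $\En(\sigma)\lesssim\en(0,4)+P(0,1)^2$. The lemma follows.
\end{proof}

\section{The Stopping Balls and the Main Estimate}\label{s.energy}

Now we use the assumption $p>1$. It turns an energy bound of size $\Lambda^2$ into one of size $\Lambda^{2-p}$.

\begin{lemma}\label{l.main}
Let $x\in\RR^d$, $r>0$ and $\Lambda\ge1$. Suppose that
\[
|R_r\nu(x)|\le\Lambda,\qquad P(x,r)\le\Lambda,\qquad\lambda(B(x,2r))\le\Lambda^pr^s,\qquad\en(x,5r)\le\Lambda^2r^{s+1}.
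\]
Then $\en(x,r)\lesssim\Lambda^{2-p}\,r\,\lambda(B(x,2r))$.
\end{lemma}

The proof occupies the rest of this section. Normalize so that $x=0$ and $r=1$. We use the threshold $h(\rho):=\Lambda\rho^{-p}$, for $0<\rho\le1$. It satisfies $h\ge1$, and
\begin{equation}\label{e.h}
\rho\,h(\rho)^{2-p}=\Lambda^{2-p}\rho^{(p-1)^2}.
\end{equation}

\subsection{The Stopping Radii}
For $y\in B(0,1)$, let
\[
\rho(y):=\sup\bigl\{0<\rho\le1\;:\;\lambda(B(y,\rho))>\rho^sh(\rho)^p\bigr\},
\]
with $\rho(y)=0$ if the set is empty. Call a radius $\rho>0$ \emph{admissible} for $y$ if $\rho(y)\le\rho\le1$. By hypothesis, $\lambda(B(y,1))\le h(1)^p$. As $\lambda(B(y,\rho))$ increases with $\rho$ and $h$ is continuous, every admissible $\rho$ satisfies
\begin{equation}\label{e.stop}
\lambda(B(y,\rho))\le\rho^sh(\rho)^p,\qquad\text{with equality if }\rho=\rho(y).
\end{equation}
From \eqref{e.holder}, $s$-growth and $p\le2$, we obtain
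\begin{equation}\label{e.mass}
|\nu|(B(y,\rho))\le\rho^sh(\rho),\qquad|f|(B(y,\rho))\le\rho^sh(\rho)^2.
\end{equation}

These bounds hold at every radius between $\rho$ and $1$. At radius $1$ we have $P(y,1)\lesssim P(0,1)\le\Lambda$ and $|R_1\nu(y)-R_1\nu(0)|\lesssim P(0,1)$. Summing over dyadic annuli, we find that
\begin{equation}\label{e.field}
P(y,\rho)+|R_\rho\nu(y)|\lesssim\Lambda+\int_\rho^1h(t)\,\frac{dt}t\lesssim h(\rho).
\end{equation}

\subsection{The Energy down to the Stopping Radius}
We claim that for $y\in B(0,1)$ and admissible $\rho$,
\begin{equation}\label{e.morrey}
\en(y,4\rho)\lesssim\omega(\rho):=\rho^{s+1}h(\rho)^2=\Lambda^2\rho^{s+1-2p}.
\end{equation}
By Lemma~\ref{l.monotone}, \eqref{e.mass} and \eqref{e.field}, we have for such $\rho$
\[
\en(y,\tau\rho)\le C_0\tau^{s-1}\en(y,4\rho)+C_\tau'\,\omega(\rho).
\]
Since $p>1$, we can fix $\tau=\tau(d,s,p)$ so small that $C_0\tau^{s-1}\le\frac12(\tau/4)^{s+1-2p}$. Let $t_k=(\tau/4)^k$ and $E_k=\en(y,4t_k)/\omega(t_k)$. As long as $t_k$ is admissible, $E_{k+1}\le\frac12E_k+C$. Also $E_0\le\Lambda^{-2}\en(0,5)\le1$. Hence $E_k\lesssim1$ whenever $t_k$ is admissible. For a general admissible $\rho$, choose $k$ with $t_{k+1}<\rho\le t_k$. Then $\en(y,4\rho)\le\en(y,4t_k)\lesssim\omega(t_k)\lesssim\omega(\rho)$, which is \eqref{e.morrey}.

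\subsection{The Stopping Term}
Apply the Vitali covering lemma to the balls $B(y,\rho(y))$ with $\rho(y)>0$. We get disjoint balls $B_j=B(y_j,\rho_j)\subset B(0,2)$, with $\rho_j=\rho(y_j)$, such that each ball of the family lies in some $4B_j$. The set
\[
\Omega:=\bigcup_j4B_j\times(0,4\rho_j]
\]
then contains all $(y,t)$ with $y\in B(0,1)$ and $0<t\le\rho(y)$.

Recall that $\en(0,1)$ is an integral over $B(0,1)\times(0,1)$. By \eqref{e.morrey}, the equality in \eqref{e.stop}, and \eqref{e.h}, the part of it over $\Omega$ is at most
\[
\sum_j\en(y_j,4\rho_j)\lesssim\sum_j\rho_j^{s+1}h(\rho_j)^2=\sum_j\rho_j\,h(\rho_j)^{2-p}\lambda(B_j)\le\Lambda^{2-p}\lambda(B(0,2)).
\]

\subsection{The Remaining Term}
Here no cancellation is needed. If $(z,t)\in B(0,1)\times(0,1)$ lies outside $\Omega$, then $t$ is admissible for $z$. By \eqref{e.mass} and \eqref{e.holder},
\[
|\nu|(B(z,t))^2\le\bigl(t^sh(t)\bigr)^{2-p}\,t^{s(p-1)}\lambda(B(z,t))=t^sh(t)^{2-p}\lambda(B(z,t)).
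\]
We have $|\varphi_t*\nu(z)|\lesssim t^{-d}|\nu|(B(z,t))$ and $2\alpha+s=d+1$. So \eqref{e.h} gives
\[
t^{2\alpha}|\varphi_t*\nu(z)|^2\lesssim\Lambda^{2-p}\,t^{(p-1)^2}\,t^{-d}\lambda(B(z,t)).
\]
By Fubini's theorem, the part of $\en(0,1)$ outside $\Omega$ is at most a multiple of
\[
\Lambda^{2-p}\lambda(B(0,2))\int_0^1t^{(p-1)^2}\,\frac{dt}t\lesssim\Lambda^{2-p}\lambda(B(0,2)).
\]
Lemma~\ref{l.main} is proved. \qed

\section{The Proof of the Cotlar Inequality}\label{s.cotlar}

Let $x$, $L$, $\eta$ and $r_1$ be as in Lemma~\ref{l.cotlar}. Implied constants may now depend on $L$ and $\eta$. Fix $r_0>0$, and set
\[
N:=1+\sup_{r\ge r_0}\Bigl\{|R_r\nu(x)|+\bigl(r^{-s-1}\en(x,r)\bigr)^{1/2}\Bigr\}.
\]
By Lemma~\ref{l.local}, $N$ is finite. We will prove, uniformly in $r_0$, that
\begin{equation}\label{e.absorb}
N\lesssim N^{2-p}+r_1^{-s}\|\nu\|.
\end{equation}
Since $2-p<1$, this implies $N\lesssim1+r_1^{-s}\|\nu\|$. The lemma follows on letting $r_0\to0$.

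\subsection{The Energy Term}
By \eqref{e.maximal} and \eqref{e.maximal2}, we have $\lambda(B(x,2r))\lesssim r^s$ and $P(x,r)\lesssim1$ for all $r$. So for $r\ge r_0$, Lemma~\ref{l.main} applies with $\Lambda$ a constant multiple of $N$. It gives
\begin{equation}\label{e.energy}
\en(x,r)\lesssim N^{2-p}\,r\,\mu(B(x,2r)),\qquad r\ge r_0.
\end{equation}
In particular $(r^{-s-1}\en(x,r))^{1/2}\lesssim N^{1-p/2}\le N^{2-p}$.

\subsection{The Doubling Radii}
Suppose that $r_0\le r<r_1$ and that $B=B(x,r)$ is doubling. As $B$ is not $\eta$-bad, there is $\phi$ supported in $5B$, with $|\phi|\le1$ and Lipschitz constant at most $2/r$, such that $|\int\phi\,d\nu|>\eta\mu(B)$. Let $\widetilde\phi$ be its convolution with a standard positive mollifier at scale $\kappa r$, where $0<\kappa<1$. Then
\[
\Bigl|\int(\phi-\widetilde\phi)\,d\nu\Bigr|\le2\kappa\,|\nu|(6B)\le2\kappa L\,50^{s+1}\mu(B).
\]
Fix $\kappa=\kappa(s,L,\eta)$ so that $|\int\widetilde\phi\,d\nu|\ge\frac12\eta\mu(B)$.

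Let $\rho=6r$, and let $v=\widetilde\phi\,e$, where $e$ is a unit vector with $e\cdot R_\rho\nu(x)=|R_\rho\nu(x)|$. By Lemma~\ref{l.balance}, \eqref{e.maximal} and \eqref{e.maximal2},
\[
|R_\rho\nu(x)|\,\mu(B)\lesssim|\mathcal Q_v(\nu_{x,\rho})|+\mu(6B).
\]
The derivatives of $v$ of order $k$ are $O_k(r^{-k})$. So we can use \eqref{e.commutator} after normalizing $B(x,\rho)$, and then Lemma~\ref{l.local} and \eqref{e.energy}:
\begin{align*}
|\mathcal Q_v(\nu_{x,\rho})|&\lesssim r^{-1}\En(\nu_{x,\rho})+r^{-s}\|\nu_{x,\rho}\|^2\\
&\lesssim r^{-1}\en(x,24r)+r^{-s}|\nu|(30B)^2\lesssim N^{2-p}\mu(48B).
\end{align*}
Since $B$ is doubling, $|R_\rho\nu(x)|\lesssim N^{2-p}$. By \eqref{e.maximal2}, the same bound holds for $|R_r\nu(x)|$.

\subsection{The Other Radii}
We pass to a doubling ball in the usual way, compare \cite{NTV98}. Let $r\ge r_0$, and write $B_i=B(x,50^ir)$. Let $k\ge0$ be the least index for which $B_k$ is doubling. It exists because $\mu$ has compact support. For $i\le k$ we have $\mu(B_i)\le50^{-(s+1)(k-i)}\mu(B_k)$. By \eqref{e.maximal2} and $s$-growth,
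\[
|R_r\nu(x)-R_{50^kr}\nu(x)|\lesssim\sum_{i=1}^k\frac{\mu(B_i)}{(50^ir)^s}\le\sum_{i=1}^k50^{-(k-i)}\lesssim1.
\]
If $50^kr<r_1$, then $|R_{50^kr}\nu(x)|\lesssim N^{2-p}$ by the previous case. Otherwise $|R_{50^kr}\nu(x)|\le r_1^{-s}\|\nu\|$. This proves \eqref{e.absorb}. Lemma~\ref{l.cotlar} follows, and with it Theorems~\ref{t.main} and \ref{t.one}. \qed

\end{document}
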